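\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{statement}{Statement}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\title{Localization and speedup for an elastic string in a Brownian potential.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an infinite elastic string whose points all move in the same two-sided Brownian potential, and prove the analogue of the theorem of Sinai and Brox. At time $t$ the height of the string is of order $(\log t)^{4/5}$, and it concentrates at the bottom of a valley which depends only on the potential. This valley is selected by an explicit recursion with memory: the string can be pulled out of a valley by rare droplets which were created long before and far away. We also compute the exact exponents of the quenched speedup probabilities. The proofs combine monotonicity, reversibility and a nucleation and growth analysis.
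\end{abstract}

\section{Introduction.}

Random walks in random environment were proposed by A.~Chernov \cite{Ch} as a model of replication, and by D.~Temkin \cite{Te} as a model for the motion of a phase boundary. Their continuous version is the diffusion in a Brownian potential $W$. By the theorems of Y.~Sinai \cite{Si} and T.~Brox \cite{Br}, the particle is found at time $t$ near the bottom of a valley of $W$, at distance of order $(\log t)^2$. When the potential has a drift, the valleys produce the limit laws of \cite{KKS,KT}. They also govern the probability of being unusually fast or slow: see \cite{CP,HS} without drift, and A.~Fribergh, N.~Gantert and S.~Popov \cite{FGP} and G.~Faraud \cite{Fa} with drift.

In all these works the moving object is a point, whereas a phase boundary is an extended object. Finitely many particles tied together were studied by C.~Gallesco, S.~M\"uller, S.~Popov and M.~Vachkovskaia \cite{GMPV}. Such a group behaves like one particle in a multiple of the potential. An infinite string cannot cross a barrier all at once, so it has to move by a different mechanism. In physics, a potential which depends only on the height of a string is known as columnar disorder \cite{KH}. We know of no limit theorem for an infinite string in a Brownian potential, and our aim is to prove one.

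Let $(W(y))_{y\in\mathbb R}$ be a Brownian motion with $W(0)=0$. A configuration of the string is a function $\phi:\Z\to\Z$, with formal energy
$$H(\phi)=\sum_{x\in\Z}\Big[\frac12\big(\phi(x+1)-\phi(x)\big)^2+W(\phi(x))\Big].$$
The process $(\phi_t)_{t\ge0}$ starts from $\phi_0\equiv0$. Each height $\phi(x)$ jumps by $+1$ or $-1$ at rate $1/(1+e^{\Delta H})$, where $\Delta H$ is the change of energy caused by the jump. Without the elastic term, the heights would be independent Sinai walks in a common environment. We write $\mathcal P$ for the law of $W$, $P_W$ for the quenched law and $\mathbb P$ for the annealed law.

The relevant scales are easy to guess. A bump of height $L$ and length $R$ has elastic energy $L^2/R$ and potential energy of order $R\sqrt L$. They are comparable when $R=L^{3/4}$, and are then of order $L^{5/4}$. We therefore set
\begin{equation}\label{scales}
L=(\log t)^{4/5},\qquad W^L(y)=L^{-1/2}W(Ly).
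\end{equation}

We now describe the limit. Let $w$ be a two-sided Brownian path. For $h>0$ let
$$r(h)=\inf\{y>0:w(y)<-h\},\qquad l(h)=\sup\{y<0:w(y)<-h\}.$$
If $r(h-)<r(h)$, we say that there is a \emph{right valley} of depth $h$, with bottom $a=r(h-)$. Its \emph{outer} and \emph{inner barriers} are
$$A=2\int_a^{r(h)}\sqrt{2(w(y)+h)}\,dy,\qquad C=2\int_{l(h)}^{a}\sqrt{2(w(y)+h)}\,dy.$$
Left valleys are defined symmetrically.

Fix $\eps>0$ and list the valleys with $A>\eps$, of both sides, by increasing depth. We update a state $(\sigma^+,\sigma^-)$, initially $(0,0)$. At a right valley, put $m=\min(\sigma^-,A/2,C/2)$ and apply the following rule.
\begin{itemize}
\item If $\sigma^+<m$, the valley \emph{holds} during the interval $(\sigma^+,m)$, and the new state is $\big(A-m,\ \min(\sigma^-,C-m)\big)$.
\item Otherwise $\sigma^+$ is increased by $\big(A-2\min(\sigma^+,\sigma^-)\big)_+$ and $\sigma^-$ is unchanged.
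\end{itemize}
At a left valley the roles of $\sigma^+$ and $\sigma^-$ are exchanged.

\begin{proposition}\label{limit}
Let $s>0$. Almost surely, for all small $\eps$, exactly one valley holds at $s$. Neither this valley nor the state which precedes it depends on $\eps$. Its bottom $b_s(w)$ is nonzero, and $(b_{\lambda s})_s$ has the same law as $(\lambda^{4/5}b_s)_s$.
\end{proposition}

Our main result is the following.

\begin{theorem}[Localization]\label{main}
For every $s>0$, as $t\to\infty$,
$$\frac{\phi_{t^s}(0)}{(\log t)^{4/5}}-b_s(W^L)\longrightarrow0\quad\text{in $\mathbb P$-probability}.$$
In particular $\big(\phi_{t^s}(0)/(\log t)^{4/5}\big)_{s>0}$ converges to $(b_s(W))_{s>0}$ in the sense of finite-dimensional distributions.
\end{theorem}

The rule has a simple meaning. Droplets cross a barrier $A$ at rate $t^{-A}$ per unit of length and time. They then spread at speed $t^{o(1)}$, so they cover the line at time $t^{A/2}$. This explains the terms $A/2$ and $C/2$ in $m$. The term $\sigma^-$ has no counterpart for one particle. While the bulk of the string was moving to the right, some droplets went to the left, with density $t^{-\sigma^-}$. If they have reached a lower level of the potential, they invade the bulk at time $t^{\sigma^-}$, however large $A$ and $C$ are.

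The second result gives the cost of being ahead of the typical position. Suppose that the valley which holds at $s=1$ is a right valley of depth $h_1$, with barriers $A,C$, preceded by the state $(\sigma^+,\sigma^-)$. For $h>h_1$ let $\Sigma^+(h,s)$, resp.\ $\Sigma^-(h,s)$, be the sum of $(A'-2s)_+$ over the outer barriers $A'$ of the right, resp.\ left, valleys with depth in $(h_1,h)$. Set
$$I^+(h)=A-2+\Sigma^+(h,1),\qquad I^-(h)=\min(\sigma^--1,\,C-2)+\Sigma^-(h,1).$$
For a left valley the definitions are symmetric.

\begin{theorem}[Quenched speedup]\label{speedup}
Fix $h>0$, and compute $r,l,h_1,I^\pm$ from $W^L$. On the event $\{h>h_1\}$,
$$P_W\big[\phi_t(0)\ge r(h)L\big]=t^{-I^+(h)+o(1)},\qquad P_W\big[\phi_t(0)\le l(h)L\big]=t^{-I^-(h)+o(1)},$$
where the terms $o(1)$ tend to $0$ in $\mathcal P$-probability.
\end{theorem}

We treat only the potential without drift and the lattice dynamics defined above.

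Several ideas come from earlier work. The energy of a critical droplet of a string is classical \cite{BL,FJ}. The division of the barrier by the space-time dimension was established for the Ising model in \cite{DS,SS,CM}, and F.~Manzo and E.~Olivieri \cite{MO} studied competing metastable states in infinite volume. Exploring the valleys scale by scale is in the spirit of \cite{LMF}. Bounding exit times from valleys by spectral estimates is as in \cite{CP,FGP,Fa}, and our path bounds are of the type used in \cite{HoS}. The new difficulties are that the potential has wells at all scales, and that infinitely many phases compete on two sides.

The plan is as follows.
\begin{itemize}
\item Section 2 contains the proof of Proposition \ref{limit}.
\item Section 3 gives upper and lower bounds in a fixed potential, assuming two lemmas.
\item Section 4 deduces Theorems \ref{main} and \ref{speedup}.
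\item Section 5 contains the proof of the two lemmas.
\end{itemize}

\section{The limit process.}

\subsection{Preliminary statements.}

Almost surely $w$ is unbounded below on both half-lines, $r(0+)=l(0+)=0$, and distinct local minima have distinct values. Hence two valleys never have the same depth, and $w>-h$ on $(r(h-),r(h))$ and on $(l(h),l(h-))$. We call $h$ \emph{regular} if it is not the depth of a valley.

Let $T(h)=2\int_{l(h)}^{r(h)}\sqrt{2(w+h)}$. This function is nondecreasing, and at the depth of a valley it jumps from $C$ to $A+C$. In particular, the outer barriers of the valleys of depth at most $h$ have a finite sum.

We write $D=\min(\sigma^+,\sigma^-)$.

\begin{lemma}\label{rule}
Before a valley, $\sigma^++\sigma^-\le C$. A valley with $A\le2D$ changes nothing. A holding valley changes $D$ from the left end of its interval to $m$, and the other valleys do not change $D$.
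\end{lemma}

\textbf{Proof:} After a holding valley $\sigma^++\sigma^-\le A+C$, and any other valley adds at most $A$ to this sum. So the sum stays below $T$, which is the first claim. Consider a right valley. If $A\le 2D$ then $m\le\sigma^+$ and the increment vanishes. If the valley holds, then $D=\sigma^+$ before the update and $D=\min(A-m,\sigma^-,C-m)=m$ after it. Finally, if $A>2D$ and $\sigma^+<\sigma^-$, then $2\sigma^+<C$ and the valley holds. So a valley with $A>2D$ which does not hold has $\sigma^-\le\sigma^+$, and $D$ is unchanged. \hfill$\square$

\medskip
A right valley is a \emph{regeneration valley} if $A>C$ and some shallower left valley has outer barrier $B>2C/3$. Let $g$ be the depth of that left valley and $C_g$ its inner barrier. By the properties of $T$,
\begin{equation}\label{small}
\text{$C_g$ and the outer barriers of all valleys between these two are at most $C-B$.}
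\end{equation}

\begin{lemma}\label{regen}
Almost surely there are regeneration valleys of arbitrarily small depth. If $\eps<B$, the state after such a valley is $(A-C/2,\,C/2)$.
\end{lemma}

\textbf{Proof:} Consider the following piecewise linear function, with $\eta$ small. On the left it descends to $-1$ at $-\eta$, makes a tent of height $1$ and base $1$, and descends again. On the right it descends to $-1-\eta$ at $\eta$, makes a tent of height $1$ and base $10$, and descends again. Every path uniformly close to it has a regeneration valley of depth at most $2$. By scaling, the probability of having one of depth at most $h$ is positive and independent of $h$. Blumenthal's law gives the first claim.

Put $\lambda=(3B-C)/2>C/2$. Before the left valley of depth $g$ we have $D\le C_g/2$. In both cases of the rule we have $\sigma^-\ge B-C_g/2\ge\lambda$ after it. As long as $\sigma^-\ge\lambda$ and $\sigma^++\sigma^-\le C$, we have $\sigma^+<C/2<\sigma^-$. So no intermediate left valley holds. An intermediate right valley has barriers $A'\le C-B$ and $C'\ge B$, so it leaves $\sigma^-\ge\min(\lambda,C'-A'/2)=\lambda$. At the regeneration valley we thus have $m=C/2>\sigma^+$, and the result follows. \hfill$\square$

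\subsection{Proof of Proposition \ref{limit}.}

Since $T(0+)=0$, there is a regeneration valley with $C/2<s$. Take $\eps<B$. After this valley the state does not depend on $\eps$, and $2D\ge C>\eps$. By Lemma \ref{rule} the omitted valleys would have no effect, so the subsequent evolution does not depend on $\eps$ either. The holding intervals are consecutive, and they cover $(C/2,\sup D)$ except for countably many endpoints.

Replacing $w$ by $\lambda^{-1/2}w(\lambda\,\cdot)$ divides positions by $\lambda$ and barriers by $\lambda^{5/4}$, and the rule is homogeneous. So $\sup D$ is positive with a scale invariant law, hence infinite. By scaling and Fubini's theorem, a fixed $s$ is almost surely not an endpoint. The same scaling gives the self-similarity. \hfill$\square$

\section{The quenched estimates.}

In this section $w$ is a fixed continuous function, $L\to\infty$, and the potential is $V(k)=\sqrt L\,w(k/L)$. We set
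$$R=L^{3/4},\qquad E=L^{5/4},\qquad n_s=e^{sE}.$$
Level $y$ means height $yL$; rounding to integers is left implicit. A probability is \emph{negligible} if it is $O(e^{-ME})$ for every $M$. Every statement has a mirror image, obtained by changing $\phi$ into $-\phi$.

\subsection{Preliminary statements.}

To each site $x$ and each edge $\{k,k+1\}$ we attach two independent Poisson processes of unit intensity on $\mathbb R_+\times[0,1]$, called clocks. A point $(t,u)$ of the first one raises $\phi(x)$ from $k$ to $k+1$, if $\phi(x)=k$ and $u$ is below the rate of this jump. The second one lowers $\phi(x)$ from $k+1$ to $k$ in the same way. The same clocks drive the string on a cycle, on an interval with frozen boundary values, and with a floor or a ceiling (jumps which violate them are suppressed). The rate of an upward jump increases with the neighbouring heights, and each site jumps at rate at most $2$. This gives the following standard facts (see \cite{Li}).

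\begin{statement}[Comparison and finite speed]\label{comp}
Two strings remain ordered if their initial states, boundary values, floors and ceilings are ordered. Adding an increasing linear function to $V$ lowers the string. Two strings with the same initial state and the same rules within distance $10n$ of $x$ agree at $x$ up to time $n$, except with probability $e^{-n}$.
\end{statement}

An event is \emph{increasing} if it is preserved by adding upward points and removing downward points. Lower bounds on the string are increasing events.

\begin{statement}[Harris--FKG inequality, {\cite[Theorem 20.4]{LP}}]\label{fkg}
Increasing events are positively correlated.
\end{statement}

A site does not jump during a unit of time with probability at least $e^{-2}$. Hence
\begin{equation}\label{time}
P\big[\exists t\in[t_0,t_1]:\phi_t(x)\le k\big]\le e^2\int_{t_0}^{t_1+1}P[\phi_t(x)\le k]\,dt.
\end{equation}

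Fix a level $\alpha$, which will be a floor. A point $a>\alpha$ is a \emph{record} if $w(a)<w(z)$ for all $z\in[\alpha,a)$. When $w\ge w(a)$ between $a$ and $z$, we set
$$S_a(z)=2\,\Big|\int_a^z\sqrt{2(w(y)-w(a))}\,dy\Big|.$$
For a record $a$, let $a^*=\inf\{z>a:w(z)<w(a)\}$ and $\Gamma(a)=S_a(a^*)$. Records accumulate at $a^*$ from the right. We say that $\phi$ has a \emph{$(y,k)$-droplet} at $x$ if $\phi\ge yL$ on $[x-kR,x+kR]$.

The two following lemmas are proved in Section 5. They concern the string with floor $\alpha$.

\begin{lemma}[Spreading]\label{spread}
Let $y$ be a record, $z\in[\alpha,y)$ and $k,s,\delta>0$. There are $k',\theta>0$ with the following property for large $L$. If the domain contains $[-2n_s,2n_s]$ and $\phi_0$ has a $(y-\theta,k')$-droplet at some $x\in[-n_s,n_s]$, then
$$P\Big[\min_{|x'|\le kR}\phi_t(x')\le zL\Big]\le e^{-(S_y(z)-\delta)E}\qquad\text{for all }t\ge n_{s+\delta}.$$
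If $x=0$, this holds for all $t\ge0$, even with a ceiling at level $y$.
\end{lemma}

\begin{lemma}[Nucleation]\label{nucl}
Let $a$ be a record with $a^*<\infty$, and $\delta>0$. There is $y>a^*$ such that, for every $k$, there are $K,\theta>0$ with the following property for large $L$. The string on $[-KR,KR]$, with boundary values at the floor and started at level $a-\theta$, forms a $(y,k)$-droplet at $0$ before time $n_\delta$ with probability at least $e^{-(\Gamma(a)+\delta)E}$.
\end{lemma}

We now return to the original string, started from $0$. For $y>0$ define
\begin{align*}
p(y,s)&=\limsup_{L\to\infty}\frac1E\log P\big[\phi_t(x)\ge yL\text{ for some }|x|\le n_s,\ t\le n_s\big],\\
q(y,s)&=\inf_{k,\theta>0}\ \liminf_{L\to\infty}\frac1E\log P\big[\phi_{n_s}\text{ has a $(y-\theta,k)$-droplet at }0\big].
\end{align*}
For $y<0$ we use the mirror definitions. The function $p$ is nondecreasing in $s$, and nonincreasing in $|y|$ on each side.

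\subsection{Lower bound.}

\begin{proposition}\label{lower}
Let $\alpha<0$ with $p(\alpha,s)<0$. Let $0<y\le y'$ be records and $0<s_0<s$. Then
$$q(y',s)\ge\min\big(0,\,q(y,s_0)+s-s_0\big)-\sum_{\text{records }a\in[y,y')}(\Gamma(a)-2s)_+.$$
If instead $y\le0<y'$, the same holds with the first term replaced by $0$.
\end{proposition}

\textbf{Proof:} In the first two steps we consider the string with floor $\alpha$ on $[-n_s,n_s]$.

\emph{Step 1: one barrier.} Let $a$ be a record with $a^*<\infty$, and $\delta>0$. We claim that there is $z>a^*$ such that, for every $k$, there are $K,\theta$ with the following property. Starting from an $(a-\theta,K)$-droplet at $0$, a $(z,k)$-droplet appears at $0$ before time $n_s$ with probability at least $e^{-((\Gamma(a)-2s)_++\delta)E}$. Moreover this probability tends to $1$ if $\Gamma(a)<2s$. The claim holds for every $s>0$.

Take $\delta'$ small and $s'=s-2\delta'$. Cut $[-n_{s'},n_{s'}]\times[n_{s'+\delta'},2n_{s'+\delta'}]$ into $N=e^{(2s'-o(1))E}$ disjoint boxes of the size given by Lemma \ref{nucl} for $\delta'$. Order them chronologically, breaking ties arbitrarily. A box is \emph{ready} if, at its initial time, the string lies above the initial state of that lemma. By Lemma \ref{spread}, each box is ready with probability $1-o(1)$. A box is \emph{successful} if its own clocks realize the event of Lemma \ref{nucl}. This has probability $\pi\ge e^{-(\Gamma(a)+\delta')E}$, independently of its readiness and of the earlier boxes.

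Let $\Pi$ be the probability that some box is ready and successful. Decomposing on the first such box gives $\Pi\ge N\pi(1-o(1)-\Pi)$, so
$$\Pi\ge(1-o(1))\frac{N\pi}{1+N\pi}.$$
Such a box produces a long droplet at a level $y>a^*$. Choose a record $y_1\in(a^*,y)$ and $z\in(a^*,y_1)$. By Lemma \ref{spread}, a $(z,k)$-droplet is present at $0$ after a further time $n_{s'+\delta'}$, with probability $1-o(1)$. This proves the claim.

\emph{Step 2: all barriers.} Suppose first that $\Gamma(a)<2s$ for all records $a\in[y,y')$. Call a level $z$ \emph{reached} if, for every $k$, there are $s'<s$ and $k',\theta$ such that a $(y-\theta,k')$-droplet at $0$ produces a $(z,k)$-droplet at $0$ before $n_{s'}$, with probability tending to $1$. All levels below $y$ are reached. Suppose that the supremum $\bar z$ of the reached levels is less than $y'$. The first minimizer $a$ of $w$ on $[\alpha,\bar z]$ is a record in $[y,y')$, and $a^*\ge\bar z$. Every level $a-\theta$ is reached. Step 1, applied with an exponent in $(\Gamma(a)/2,s)$, shows that a level above $a^*$ is reached. This is a contradiction, so all levels below $y'$ are reached.

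In general only finitely many records of $[y,y')$ have $\Gamma\ge2s$. We cross each of them by Step 1, with an exponent slightly less than $s$, and use the previous argument in between. Lemma \ref{spread} keeps the final droplet in place. Let $\Sigma$ be the sum in the proposition. We have shown that for all $k,\theta,\delta$, a $(y-\theta',k')$-droplet at $0$, with suitable $\theta'$ and $k'$, gives a $(y'-\theta,k)$-droplet at any prescribed time in $[n_s/2,n_s]$, with probability at least $e^{-(\Sigma+\delta)E}$.

\emph{Step 3: the original string.} Let $s_0<s_1<s$. By finite speed, the neighbourhoods at time $n_{s_0}$ of points spaced by $30n_{s_0}$ are independent, up to a negligible error. So there is at that time a droplet of level close to $y$ and of any prescribed length in $[-n_{s_1},n_{s_1}]$, with probability at least
$$\exp\big(E\min(0,q(y,s_0)+s_1-s_0)-o(E)\big).$$
If $y\le0$, the initial state already contains one.

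Let $G$ be the event that such a droplet exists, and that the string with floor $\alpha$ started from it has a $(y'-\theta,k)$-droplet at $0$ at time $n_s$. Lemma \ref{spread} brings the droplet to the origin, and Step 2 then bounds $P[G]$ from below. Let $F$ be the event that the original string stays above level $\alpha$ for $|x|,t\le n_s$. Both events are increasing and $P[F]\to1$, so $P[F\cap G]\ge P[G]/2$ by Statement \ref{fkg}. On $F$ the original string dominates the auxiliary one. We conclude by letting $s_1\uparrow s$. \hfill$\square$

\subsection{Upper bounds.}

The first bound says that the costs of successive barriers add up.

\begin{proposition}\label{up1}
If $0<a<\beta$ and $w>w(a)$ on $(a,\beta]$, then
$$p(\beta,s)\le p(a,s)-(S_a(\beta)-2s)_+.$$
\end{proposition}

\textbf{Proof:} By finite speed we may work on a cycle of length $30n_s$. If the string reaches level $\beta$ before $n_s$, two events occur. First, it reaches level $a$. This depends only on the clocks of the edges below $aL$, and has probability at most $e^{(p(a,s)+o(1))E}$ plus a negligible term. Second, the string with floor $a$ and ceiling $\beta$, started from its floor, reaches its ceiling. This depends only on the clocks above $aL$. By the mirror image of Lemma \ref{spread} and by (\ref{time}), it has probability at most $e^{(2s-S_a(\beta)+o(1))E}$. The two events are independent. \hfill$\square$

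\medskip
The second bound says that once a deep valley has invaded the line, the string can only go back by crossing the whole inner barrier.

\begin{proposition}\label{up2}
Let $\alpha<0<a$, with $a$ a record. Suppose that $q(a,s_0)+s_1-s_0>0$ for some $0<s_0<s_1$. Then for $s>s_1$,
$$p(\alpha,s)\le\max\big(p(\alpha,s_1)+s-s_1,\ 2s-S_a(\alpha)\big).$$
If moreover $p(\alpha,s)<0$, then $P[\phi_{n_s}(0)\le zL]\to0$ for all $z<a$.
\end{proposition}

\textbf{Proof:} We work again on a cycle of length $30n_s$. Let $\phi'\ge\phi$ be the string with floor $\alpha$. The two strings agree until $\phi$ reaches level $\alpha$.

Choose $s_2<s_1$ with $q(a,s_0)+s_2-s_0>0$. By the independence used in Step 3 above, except with negligible probability, $\phi'_{n_{s_0}}$ has a long droplet of level close to $a$ within distance $n_{s_2}$ of a given site $x$. Lemma \ref{spread} then gives, uniformly in $t\ge n_{s_1}$,
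\begin{equation}\label{invaded}
P[\phi'_t(x)\le zL]\le e^{-(S_a(z)-o(1))E},\qquad z\in[\alpha,a).
\end{equation}
Suppose that $\phi$ reaches level $\alpha$ before $n_s$. Either it does so before $n_{s_1}$, in one of $O(n_s/n_{s_1})$ intervals of length $n_{s_1}$, or $\phi'$ touches its floor during $[n_{s_1},n_s]$. With (\ref{time}) and (\ref{invaded}), this gives the first claim. If $p(\alpha,s)<0$, then $\phi=\phi'$ up to time $n_s$ with probability tending to $1$, and the second claim follows from (\ref{invaded}). \hfill$\square$

\section{Localization and speedup.}

Let $w$ be a Brownian motion. For each $L$, the function $W(y)=\sqrt L\,w(y/L)$ is a Brownian motion with $W^L=w$, and (\ref{scales}) reads $t^s=n_s$. It is therefore enough to prove both theorems for almost every fixed $w$, in the setting of Section 3.

Note that, with a floor at $l(h_0)$, the points $r(h)$ with regular $h>h_0$ are records. The records to the right of such a point which have $\Gamma>0$ are the bottoms of right valleys, and $\Gamma$ is their outer barrier.

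\subsection{A holding valley.}

Consider a right valley of depth $h_1$, with bottom $a$ and barriers $A,C$. Let $\sigma^+,\sigma^->0$ satisfy $\sigma^+<m=\min(\sigma^-,A/2,C/2)$. We use three conditions.
\begin{itemize}
\item[(a)] For each $s_1>\sigma^+$ there is $s_0<s_1$ with $q(a,s_0)+s_1-s_0>0$.
\item[(b)] $\lim_{s\downarrow\sigma^+}p(l(h),s)\le\sigma^+-\sigma^-$ for regular $h<h_1$ close to $h_1$.
\item[(c)] $\limsup_{s\uparrow\sigma^+}q(l(h),s)\ge\sigma^+-\sigma^-$ for regular $h>h_1$ close to $h_1$.
\end{itemize}

\begin{lemma}\label{hold}
Assume (a) and (b), and let $h>h_1$ be regular. For $s>\sigma^+$,
\begin{equation}\label{holdup}
\begin{split}
p(r(h),s)&\le 2s-A-\Sigma^+(h,s),\\
p(l(h),s)&\le\max(s-\sigma^-,\,2s-C)-\Sigma^-(h,s).
\end{split}
\end{equation}
For $s\in(\sigma^+,m)$ we have $\phi_{n_s}(0)/L\to a$ in probability, and
\begin{equation}\label{holdlow}
q(r(h),s)\ge2s-A-\Sigma^+(h,s),\qquad q(l(h),s)\ge2s-C-\Sigma^-(h,s).
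\end{equation}
If (c) holds as well, then also $q(l(h),s)\ge s-\sigma^--\Sigma^-(h,s)$.
\end{lemma}

\textbf{Proof:} Take $\beta\in(a,r(h_1))$ and $\alpha=l(h_0)$, with $h_0<h_1$ regular and close to $h_1$. Proposition \ref{up1}, and Proposition \ref{up2} with $s_1\downarrow\sigma^+$, give
$$p(\beta,s)\le2s-S_a(\beta),\qquad p(\alpha,s)\le\max\big(s-\sigma^-,\,2s-S_a(\alpha)\big).$$
Now $S_a(\beta)\to A$ as $\beta\uparrow r(h_1)$, and $S_a(\alpha)\to C$ as $h_0\uparrow h_1$. Applying Proposition \ref{up1} or its mirror image to each deeper valley with outer barrier above $2s$, we get (\ref{holdup}).

Let $s\in(\sigma^+,m)$. We can choose $\alpha$ and $\beta$ so that $p(\alpha,s)<0$ and $p(\beta,s)<0$. By Proposition \ref{up2}, $\phi_{n_s}(0)\ge(a-\theta)L$ with probability tending to $1$, for every $\theta>0$. Near the origin and up to time $n_s$, the string agrees with the string with ceiling $\beta$, with probability tending to $1$. The latter starts below level $a$, and $a$ is a record in the mirror sense for the ceiling $\beta$. So the mirror image of Lemma \ref{spread} gives $\phi_{n_s}(0)\le(a+\theta)L$ with probability tending to $1$.

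The first bound in (\ref{holdlow}) is Proposition \ref{lower} with floor $\alpha$ and $y=a$, in view of (a). For the second bound we use the mirror image of Proposition \ref{lower} with ceiling $\beta$, starting from $y=a$. This point is on the opposite side of the origin, so the first term is $0$. The first barrier met is $C$, and the next ones are those of the deeper left valleys. Under (c) we may instead start from $y=l(h')$, with $h'>h_1$ close to $h_1$, and let $s_0\uparrow\sigma^+$ along a suitable sequence. This gives the last bound. \hfill$\square$

\subsection{The induction.}

Consider a valley of depth $h_1$, and let $(\sigma^+,\sigma^-)$ be the state after it. We say that this state is \emph{valid} if the following holds for all regular $h>h_1$, together with the same statements for $l(h)$ and $\sigma^-$.
\begin{itemize}
\item[(V1)] $p(r(h),s)<0$ for $s<D$, and $\lim_{s\downarrow D}p(r(h),s)\le D-\sigma^+$.
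\item[(V2)] If no valley with depth in $(h_1,h)$ has $A>2D$, then
$$\limsup_{s\uparrow D}q(r(h),s)\ge D-\sigma^+.$$
\end{itemize}

\begin{lemma}\label{induction}
The state after a regeneration valley is valid, and so are all later states. Every later holding valley satisfies (a), (b) and (c), or their mirror images.
\end{lemma}

\textbf{Proof:} Consider a regeneration valley of depth $h_1$ and bottom $a$, with $B$ and $g$ as in Section 2. Let $s\in((C-B)/2,B/2)$. By the mirror image of Proposition \ref{up1}, there is $\alpha\in(l(g),l(g-))$ with $p(\alpha,s)<0$. For this floor $y=l(g-)$ is a record, with $\Gamma(y)=C_g$. By (\ref{small}), all records in $[y,a)$ have $\Gamma\le C-B<2s$. So Proposition \ref{lower} gives $q(a,s)=0$. Proposition \ref{up1} also gives $p(l(h),s)\le2s-B$ for $h>g$.

Thus (a) and (b) hold with $(C-B)/2$ in place of $\sigma^+$ and $(3B-C)/2$ in place of $\sigma^-$. For these values $m=C/2$. Letting $s\to m$ in (\ref{holdup}) and (\ref{holdlow}) shows that the state $(A-C/2,C/2)$ is valid.

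Now suppose that the state after depth $h_1$ is valid. Let $h_2$ be the depth of the next valley with $A>2D$, say a right valley with bottom $a$. The valleys in between do not change the state. Choose regular depths $h_1<h_0<h<h_2$. By (V1), the floor $l(h_0)$ can be used in Proposition \ref{lower} for all $s<D$. Together with (V2), this gives for every record $y'\ge r(h)$
\begin{equation}\label{propag}
\limsup_{s\uparrow D}q(y',s)\ge D-\sigma^+-\sum_{\text{records }a'\in[r(h),y')}(\Gamma(a')-2D)_+.
\end{equation}
The mirror inequality holds on the left, with ceiling $r(h_0)$.

If the valley does not hold, $D$ is unchanged and $\sigma^+$ increases by $A-2D$. Then (V1) for the new state follows from Proposition \ref{up1} and the monotonicity of $p$. Condition (V2) follows from (\ref{propag}) and its mirror image.

If the valley holds, then $D=\sigma^+$. Condition (a) follows from (\ref{propag}) with $y'=a$, and (b) is part of (V1). Condition (c) follows from the mirror image of (\ref{propag}), since no left valley with depth in $(h_1,h_2]$ or just above $h_2$ has $A>2D$. So Lemma \ref{hold} applies. Its bounds are negative for $s<m$. At $s=m$ their main terms are
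$$m-(A-m)\qquad\text{and}\qquad m-\min(\sigma^-,C-m).$$
This is the validity of the new state. Below any given depth, only finitely many valleys after the regeneration valley have $A>2D$, so the induction reaches every later state. \hfill$\square$

\subsection{Proof of Theorems \ref{main} and \ref{speedup}.}

Fix $s>0$ and choose a regeneration valley with $C/2<s$. The valley which holds at $s$ comes after it. By Lemmas \ref{induction} and \ref{hold}, $\phi_{n_s}(0)/L\to b_s(w)$ in probability. This proves Theorem \ref{main}.

For Theorem \ref{speedup} take $s=1$, and note that a fixed $h$ is almost surely regular. The upper bounds are (\ref{holdup}). For regular $h'>h$ we have $r(h')>r(h)$, so
$$\liminf_{L\to\infty}\frac1E\log P[\phi_{n_1}(0)\ge r(h)L]\ge q(r(h'),1),$$
and similarly on the left. We apply the lower bounds of Lemma \ref{hold} and let $h'\downarrow h$. \hfill$\square$

\section{Proof of the lemmas.}

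\subsection{Preliminary statements.}

Fix the floor $\alpha$, a ceiling and $K>0$. A \emph{state} is a configuration between floor and ceiling which equals the floor outside $[-KR,KR]$. Let $G(\psi)=\frac12\sum_x(\psi(x+1)-\psi(x))^2$, and let $H(\psi)$ be $G(\psi)$ plus the sum of $V(\psi(x))$ over this interval. The string is a Markov chain on the states, reversible with respect to $\mu\propto e^{-H}$. There are $e^{o(E)}$ states, $|H|=O(L^3)$, every allowed jump has rate at least $e^{-O(L)}=e^{-o(E)}$, and the total jump rate is $o(E)$.

The next lemma holds for this chain, also with a floor and a ceiling depending on the site. We write $\tau$ for hitting times, and $T\ge1$.

\begin{lemma}\label{chain}
\begin{itemize}
\item[(i)] $P_\psi[X_t=\chi]\le e^{H(\psi)-H(\chi)}$, and
$$P_\psi[\tau_\chi\le T]\le T\,e^{H(\psi)-H(\chi)+o(E)}\,P_\chi[\tau_\psi\le T+1].$$
\item[(ii)] If $\psi$ and $\chi$ are joined by a path on which $H\le\min H+\theta E$, then the laws of $X_T$ from $\psi$ and from $\chi$ are within $T^{-1/2}e^{(\theta/2+o(1))E}$ in total variation.
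\item[(iii)] Suppose that every state is joined to a set $\mathcal B$ by a path on which $H$ exceeds its initial value by at most $\theta E$. If $\delta>\theta$, then $\sup_\psi P_\psi[\tau_{\mathcal B}>n_\delta]$ is negligible.
\end{itemize}
\end{lemma}

\textbf{Proof:} The first bound in (i) is reversibility. For the second, integrate the reversibility identity over $[0,T+1]$, and use that the chain stays at $\chi$ for a unit of time with probability $e^{-o(E)}$.

Let $\mathcal D$ be the Dirichlet form. Paths may be taken self-avoiding, hence of length $e^{o(E)}$. For $0\le F\le1$ the spectral theorem gives $\mathcal D(P_TF)\le1/T$. The Cauchy--Schwarz inequality along the path then gives (ii).

If $F$ vanishes on $\mathcal B$, the same inequality gives $\mu(\psi)F(\psi)^2\le e^{(\theta+o(1))E}\mathcal D(F)$. Summing over $\psi$, the chain killed on $\mathcal B$ has lowest eigenvalue $\lambda\ge e^{-(\theta+o(1))E}$. Then (iii) follows from $P_\psi[\tau_{\mathcal B}>T]\le\mu(\psi)^{-1/2}e^{-\lambda T}$. \hfill$\square$

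\medskip
We also need the continuous approximation of $H$. Adding a constant to $w$ changes nothing, so we may replace $w$ by $u=w-\text{const}$. Set $\mathcal E(f)=\int_{-K}^K\big(\frac12f'^2+u(f)\big)$. On states with $G\le ME$, for fixed $M$,
\begin{equation}\label{holder}
|\psi(x)-\psi(x')|\le L\sqrt{2M|x-x'|/R}.
\end{equation}
Hence $H(\psi)=(\mathcal E(f)+o(1))E$ uniformly, where $f$ interpolates linearly the values $f(x/R)=\psi(x)/L$. Conversely, rounding a Lipschitz function $f$ with $f(\pm K)=\alpha$ gives a state with $H\le(\mathcal E(f)+o(1))E$.

Where $u\ge0$, a piece of profile going from $z$ to $z'$ has energy at least $|\int_z^{z'}\sqrt{2u}|$, because $\frac12f'^2+u\ge|f'|\sqrt{2u}$. For any sign of $u$, the \emph{front} solving $|f'|=\sqrt{2u_+(f)+\delta'}$ has energy at most $|\int_z^{z'}\sqrt{2u_++\delta'}|$. We always take $\delta'$ as small as needed.

Finally, two states with $G\le ME$ at uniform distance at most $\eta L$ are joined by a path which stays between them and on which
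\begin{equation}\label{path}
H\le\max(H(\psi),H(\psi'))+(\omega(\eta)+o(1))E.
\end{equation}
Here $\omega(\eta)\to0$ as $\eta\to0$, and $\omega$ depends only on $w$ and the box. Indeed, follow the rounded linear interpolation, one site at a time. The function $G$ is convex, rounding changes it by $O(\sqrt{RE}+R)=o(E)$, and $w$ is uniformly continuous on the range of levels.

\subsection{Growth of seeds.}

For $\eps>0$ let $H^\eps$ be the energy for the tilted potential $w(y)+\eps y$. Fix $\eps,\eta_0\in(0,1)$ and $M_0$. A \emph{seed} is a state $g$ with $G(g)\le M_0E$ such that
$$H^\eps(g)\le H^\eps(\psi)\qquad\text{for all states $\psi$ with }g-\eta_0L\le\psi\le g.$$
Its \emph{top} is $\bar g=\max g/L$. For $\psi$ as above,
\begin{equation}\label{stable}
H(\psi)-H(g)\ge c\,\big(\|g-\psi\|_\infty/L\big)^3E,
\end{equation}
where $c>0$ depends only on the fixed parameters. Indeed, the left side is at least $\eps L^{-1/2}\sum_x(g-\psi)(x)$. If it is less than $E$, then (\ref{holder}) applies to $g-\psi$, which therefore exceeds half its maximum $\rho L$ on at least $c'\rho^2R$ sites.

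\begin{lemma}\label{growth}
Let $\delta,\theta>0$. There is $\eta>0$ such that the following holds for the string with floor $\alpha$, uniformly over seeds, for all $k,s,M$.
\begin{itemize}
\item[(i)] If $\phi_0\ge g-\eta L$, then $\phi\ge g$ at some time before $n_\delta$, with probability at least $e^{-o(E)}$.
\item[(ii)] If $\phi_0\ge g$, a $(\bar g-\theta,k)$-droplet appears at $0$ before $n_\delta$, with probability tending to $1$.
\item[(iii)] There is $k'$ such that, if $\phi_0$ has a $(\bar g-\eta/2,k')$-droplet at some $x\in[-n_s,n_s]$, then a $(\bar g-\theta,k)$-droplet appears at $0$ before $n_{s+\delta}$, with probability at least $1-e^{-ME}$.
\end{itemize}
Only the clocks within distance $O(R)$ of $0$, or of $[-n_s,n_s]$ in (iii), are used.
\end{lemma}

\textbf{Proof:} Let $\delta_1=\min(\delta/2,c\eta_0^3/8)$ and $T=n_{\delta_1}$. Choose $\eta<\min(\theta,\eta_0)$ with $\omega(\eta)<\delta_1/4$. Let $X$ be the chain with ceiling $g$, started from $\psi_0=\max(g-\eta L,\alpha L)$. Let $Y$ be the same chain with the additional floor $g-\eta_0L$. The state $g$ minimizes $H$ among the states of $Y$, and $H(\psi_0)\le H(g)+(\omega(\eta)+o(1))E$.

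By (\ref{stable}) and Lemma \ref{chain}(i), $Y$ does not reach distance $\eta_0L$ from $g$ before $T$, except with exponentially small probability (that is, at most $e^{-c'E}$). So $X_T=Y_T$ with the same exception. By (\ref{path}) and Lemma \ref{chain}(ii), starting $Y$ from $g$ instead of $\psi_0$ changes the law of $Y_T$ by an exponentially small amount. From $g$, the spectral theorem gives $P_g[Y_T=g]\ge\mu(g)\ge e^{-o(E)}$. Moreover (\ref{stable}) and Lemma \ref{chain}(i) show that $Y_T\ge g-\eta L/2$, except with exponentially small probability. Hence, for some $c_1>0$,
\begin{equation}\label{relax}
P[X_T=g]\ge e^{-o(E)},\qquad P[X_T\ge g-\eta L/2]\ge1-e^{-c_1E}.
\end{equation}
The first bound proves (i).

By (\ref{holder}) we can fix $\rho>0$ such that a translation by at most $\rho R$ changes $g$ by at most $\eta L/4$. Let $g_i$ be $g$ translated by $i\lfloor\rho R\rfloor$. Call $i$ \emph{good} at step $j$ if $\phi_{jT}\ge g_i-\eta L/2$. Call $(i,j)$ \emph{open} if the second event of (\ref{relax}) occurs for $g_i$, with the clocks of the period $[jT,(j+1)T]$. If $i$ is good at step $j$, $|i-i'|\le1$ and $(i',j)$ is open, then $i'$ is good at step $j+1$. A long enough interval of good indices around $0$ gives a $(\bar g-\theta,k)$-droplet at $0$. All pairs in a fixed finite set are open with probability tending to $1$, and this proves (ii).

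For (iii), let $F$ be a large integer. Call the interval $J_i=[i-F,i+F]$ \emph{occupied} if more than $F$ of its indices are good. Suppose that $J_i$ is occupied, and let $U=J_i\cup J_{i'}$ with $|i-i'|\le 1$. Consider the next $F+1$ blocks of $2F+2$ steps, and suppose that at most $F$ pairs over $U$ are closed during these blocks. Then some good index meets no closed pair, and stays good. Some block contains no closed pair, and at its end all of $U$ is good. At most $F$ indices are lost afterwards, so $J_{i'}$ is occupied at the end of the last block.

Each pair is independent of all but a bounded number of the others, and this number does not depend on $F$. So the probability of more than $F$ closed pairs is $O(e^{-c_2FE})$, with $c_2>0$ independent of $F$. Take $F$ large, and then $k'$ so large that some $J_i$ near $x$ is initially occupied. We move the occupied interval to $J_0$ in at most $n_s$ such moves, and make one more move with $i=i'=0$. During it all of $J_0$ is good at some step. A union bound finishes the proof. \hfill$\square$

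\subsection{Proof of Lemma \ref{spread}.}

We begin with $x=0$. Take $u=w-w(y)$, which is positive on $[\alpha,y)$. The string dominates the chain in a box $[-KR,KR]$ with ceiling $y$.

Let $f_0$ consist of two fronts between $\alpha$ and $y$, joined by a plateau, so that $\mathcal E(f_0)\le S_y(\alpha)+\delta/8$. Choose $\theta_1<y-z$ with $S_y(y-\theta_1)\le\delta/8$. Then choose $K$ so large that $f_0$ fits in the box and
$$(K-k)\min_{[\alpha,y-\theta_1]}u>2S_y(\alpha).$$
Let $f$ be a profile with $f\le z$ somewhere in $[-k,k]$. If $f\le y-\theta_1$ on $[-K,-k]$ or on $[k,K]$, then $\mathcal E(f)>2S_y(\alpha)$. Otherwise $f$ goes from $\alpha$ to $y-\theta_1$, down to $z$, up to $y-\theta_1$ and down to $\alpha$. In both cases
$$\mathcal E(f)\ge S_y(\alpha)+S_y(z)-\delta/4.$$
For $\theta$ small, $\min(f_0,y-\theta)$ has energy at most $S_y(\alpha)+\delta/4$, and it lies below a $(y-\theta,K)$-droplet. We start the chain from this profile. Summing Lemma \ref{chain}(i) over the $e^{o(E)}$ possible final states gives the bound, for all $t\ge 0$.

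For general $x$, let $K,\theta$ be the constants just obtained for $\delta/2$. Take $\eps$ so small that the tilted potential is smaller at $y$ than everywhere on $[\alpha,y-\theta/2]$. Let $g$ minimize $H^\eps$ in a very long box with ceiling $y$. Comparing with the flat state shows that $G(g)=O(E)$, so $g$ is a seed. Comparing with two fronts and a plateau at $y$ shows that $y-\theta/2\le\bar g\le y$. By Lemma \ref{growth}(iii), a long droplet at $x$ with level close enough to $y$ produces a $(y-\theta,K)$-droplet at $0$ before $n_{s+\delta}$. The probability of failure is at most $e^{-ME}$, with $M$ as large as we wish. The strong Markov property and the case $x=0$ finish the proof. \hfill$\square$

\subsection{Proof of Lemma \ref{nucl}.}

We write $\Gamma=\Gamma(a)$. We take $\delta<1/10$ and prove the lemma with $8\delta$ in place of $\delta$.

\emph{A path over the barrier.} Choose $b>a^*$ with $w(b)<w(a)$, so close to $a^*$ that $2\int_a^b\sqrt{2(w-w(a))_+}<\Gamma+\delta$. Let $u(z)=w(z)+\eps z-\text{const}$, normalized by $\min_{[\alpha,a]}u=0$, and let $a_\eps$ be its first minimizer on $[\alpha,a]$. Since $a$ is a record, $a_\eps\to a$ as $\eps\to0$. We fix $\eps$ so small that
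$$a_\eps>\alpha,\qquad u(b)<0,\qquad 2\int_{a_\eps}^b\sqrt{2u_+}<\Gamma+\delta.$$
We use $u$ to define $\mathcal E$ and $H^\eps$, and put $e_0=2\int_\alpha^{a_\eps}\sqrt{2u}$. We work in a box with ceiling $b$ and $K$ large.

As in the previous proof, every profile with values in $[\alpha,a]$ has energy at least $e_0-\delta$. Call a state \emph{low} if it lies below level $a+\theta$, where $\theta$ will be chosen small. Truncation at level $a$ decreases $G$ and hardly changes the potential term. So low states satisfy $H^\eps\ge(e_0-2\delta)E$.

Start from two fronts joined by a plateau at $a_\eps$, truncated at $a-\theta$. Remove the truncation continuously. Raise on the plateau a bump made of two fronts, until it reaches $b$. Then insert a growing plateau at $b$, which lowers the energy linearly. By (\ref{path}) we obtain a path of states $\psi_0,\dots,\psi_J$ with
\begin{equation}\label{over}
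\psi_0\le(a-\theta)L,\qquad H^\eps(\psi_j)\le(e_0+\Gamma+3\delta)E,\qquad H^\eps(\psi_J)\le(e_0-\tfrac12)E.
\end{equation}

\emph{Reaching a high seed.} Let $Z$ be the chain for the tilted potential in this box. The string dominates it. Let $T=n_\delta$, and choose $\eta_0$ with $\omega(\eta_0)<\delta/2$, where $\omega$ refers to the tilted potential. Let $\mathcal B_0$ be the set of states with $H^\eps\ge(e_0+\Gamma+1)E$. Choose $M_0$ so that $G\le M_0E$ outside $\mathcal B_0$. Let $\eta$ be given by Lemma \ref{growth} for these seeds, and take $\theta<\eta/3$.

From a state outside $\mathcal B_0$ which is not a seed, we can go down by at most $\eta_0L$ to a state of smaller energy. Iterating, we end at a seed. By (\ref{path}) and Lemma \ref{chain}(iii), $Z$ hits a seed or $\mathcal B_0$ before $T$, except with negligible probability. By (\ref{over}) and Lemma \ref{chain}(i), it is exponentially unlikely to hit $\mathcal B_0$ before $T$ from any $\psi_j$, or to hit a low state before $T$ from $\psi_J$.

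Call a seed \emph{high} if it is not low. There is therefore a first index $j$ such that, from $\psi_j$, a high seed is hit before $T$ with probability at least $1/3$. If $j=0$, the initial state of the string dominates $\psi_j$. If $j\ge1$, then from $\psi_{j-1}$ a low seed is hit before $T$ with probability at least $1/3$. So some low seed $\chi$ satisfies $P_{\psi_{j-1}}[\tau_\chi\le T]\ge e^{-o(E)}$. By Lemma \ref{chain}(i),
$$P_\chi[\tau_{\psi_{j-1}}\le T+1]\ge e^{-(\Gamma+6\delta+o(1))E}.$$
The initial state of the string lies above $\chi-\eta L$. By Lemma \ref{growth}(i), the string gets above $\chi$ before $T$ with probability $e^{-o(E)}$. The jump from $\psi_{j-1}$ to $\psi_j$ costs another factor $e^{-o(E)}$. In both cases, the string gets above a high seed before $4T$ with probability at least $e^{-(\Gamma+7\delta)E}$.

\emph{A high seed lies beyond the barrier.} Let $g$ be a high seed, $k_a=\lfloor aL\rfloor$ and $v=(g-k_a)_+$. Let $V^\eps$ be the tilted potential. For finitely supported $v':\Z\to\Z_+$, put
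$$H_a(v')=G(v')+\sum_x\big(V^\eps(k_a+v'(x))-V^\eps(k_a)\big).$$
Suppose $v-\eta_0L\le v'\le v$. Then $\psi=\min(g,k_a)+v'$ is a competitor in the definition of a seed. When $G(\psi)$ is expanded, the cross terms come from the edges where $g$ crosses $k_a$, and they are not larger than for $v'=v$. Therefore
\begin{equation}\label{cap}
H_a(v')-H_a(v)\ge H^\eps(\psi)-H^\eps(g)\ge0.
\end{equation}
Let $v_j$ be $v$ translated by $j$, and $m_j=\max(v_0,\dots,v_j)$. By (\ref{holder}), $m_j\ge v_j\ge v_{j+1}-\eta_0L$. Since $H_a$ is submodular, (\ref{cap}) gives
$$H_a(m_{j+1})\le H_a(m_j)+H_a(v_{j+1})-H_a(\min(m_j,v_{j+1}))\le H_a(m_j).$$
But $m_j$ equals $\max v$ on at least $j$ sites, and is nonzero on at most $2KR+1$ other sites. Letting $j\to\infty$ we get $V^\eps(\max g)\le V^\eps(k_a)$. As $\bar g\ge a+\theta$, this means
$$w(\bar g)\le w(a)-\eps\theta+o(1).$$
Since $w$ is continuous and $w\ge w(a)$ on $[a,a^*]$, we have $\bar g\ge a^*+2\theta'$, for some $\theta'>0$ which depends neither on $g$ nor on $L$.

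Set $y=a^*+\theta'$. Given $k$, we enlarge the box and apply Lemma \ref{growth}(ii). With probability tending to $1$, the high seed produces a $(y,k)$-droplet at $0$ within a further time $T$. This proves Lemma \ref{nucl}. \hfill$\square$

\end{document}
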